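# Atoroidal aspherical 4-manifolds whose groups lie in no hyperbolic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group with a finite 3-dimensional classifying space that has no Baumslag–Solitar subgroups and is not hyperbolic. It does not even embed in a hyperbolic group. We also construct closed aspherical manifolds, in every dimension $n\ge4$, whose fundamental groups have no Baumslag–Solitar subgroups and embed in no hyperbolic group. The simplest is a double cover of $T^4\#\overline{T^4}$ branched along five disjoint surfaces of genus two. The obstruction to hyperbolicity is a group-theoretic form of one that Cremaschi used for open 3-manifolds.

## 1. Introduction

A torsion-free hyperbolic group is of type F (it has a finite classifying space) and is BS-free (it contains no Baumslag–Solitar group, and in particular no $\mathbb Z^2$). A question attributed to Gromov asks whether the converse holds [Bes, Q 1.1].

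**Previous results.** Brady [Bra] found a finitely presented non-hyperbolic subgroup of a hyperbolic group, but it is not of type F. Italiano, Martelli and Migliorini [IMM] found one of type F, which answered the general question negatively. Martelli [Mar] then found a CAT(0) example. These last two groups have cohomological dimension 4, come from singular 4-dimensional pseudo-manifolds, and are subgroups of hyperbolic groups.

The answer is positive for 3-manifold groups, for free-by-cyclic groups and for several other classes (see [GKL]). A recent preprint [OAI] gives a positive answer for one-relator groups. Kent and Leininger [KL] constructed closed aspherical 4-manifolds with BS-free groups, which they expect to be hyperbolic.

To my knowledge, the following three questions were open.

1. Is a BS-free group with a finite classifying space of dimension at most 3 hyperbolic? This is Question 1.1 of Gardam, Kielak and Logan [GKL].
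2. If the fundamental group of a closed aspherical 4-manifold is BS-free, is it hyperbolic? This would be a coarse 4-dimensional analogue of the hyperbolization theorem.
3. Does every BS-free group of type F at least embed in a hyperbolic group? The possibility of a counterexample of this stronger kind is raised in [GKL, §1].

We answer all three negatively. Say that a group has *cyclic centralizers* if the centralizer of every nontrivial element is infinite cyclic. Such a group is torsion-free. It is also BS-free, because every Baumslag–Solitar group has a non-cyclic abelian subgroup.

**Theorem A.** *For each $m\ge2$, let $W_m$ be the compact smooth 4-manifold with boundary defined in §3, and let $X_m$ be its double.*

1. *Both manifolds are aspherical. The group $\pi_1W_m$ has a finite 3-dimensional classifying space and cohomological dimension 3. The closed manifold $X_m$ has Euler characteristic $8m-10$.*
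2. *Both $\pi_1W_m$ and $\pi_1X_m$ have cyclic centralizers.*
3. *Neither group embeds in a hyperbolic group.*

**Theorem B.** *For every $n\ge4$ there is a closed smooth aspherical $n$-manifold whose fundamental group has cyclic centralizers and embeds in no hyperbolic group.*

By geometrization, the bound $n\ge4$ is sharp. Groups with cyclic centralizers are algebraically hyperbolic in the sense of [GKL], so Theorem A also answers their Question 1.2. In high dimensions, non-hyperbolic BS-free manifold groups can already be obtained by applying the reflection trick of [AOS] to the group of [IMM]; there the new point is the non-embedding. Gromov's question for 2-dimensional groups is not settled here.

**The idea and its sources.** Cremaschi [Cr] starts with a toroidal 3-manifold and passes to an infinite cyclic cover, in which the torus unwraps to an annulus. The cover is atoroidal, but it contains infinitely many different one-holed tori with homotopic boundaries. In a hyperbolic metric, an area bound would force essential pieces of all of them to lie near that one curve, which is impossible.

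We produce this configuration inside a compact manifold $W$. The group $\pi_1W$ has an automorphism $\phi$ that fixes the boundary subgroup pointwise. The mapping torus of $\phi$ therefore contains tori, but they all unwrap in the infinite cyclic cover. Iterating $\phi$ gives infinitely many one-holed tori with a common boundary.

To prove that $W$ is aspherical and atoroidal, we use Martelli's description [Mar] of a fibred hyperbolic 5-manifold. The lattice $\mathbb Z[e^{2\pi i/5}]$, the golden-ratio automorphism and the decomposition into ideal cross-polytopes all come from that paper. His fibre is a branched cover with flat boundary. We branch to a higher order, in the spirit of Gromov–Thurston [GT]. This makes the boundary hyperbolic, while the 5-dimensional space stays locally CAT$(-1)$. We prove by hand everything we need about the cross-polytopes.

## 2. The obstruction

The following is a group-theoretic form of Cremaschi's argument. Finiteness statements of this kind are classical (compare [Del]), and we give a direct proof. We write $[A,B]=ABA^{-1}B^{-1}$.

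**Proposition 2.1.** *Let $\Gamma$ be a torsion-free subgroup of a hyperbolic group $K$, and let $1\ne c\in\Gamma$. Only finitely many subgroups of $\Gamma$ are generated by a pair $A,B$ with $[A,B]=c$.*

*Proof.* Fix a Cayley graph of $K$, with word length $|\cdot|$ and Gromov product $(g\cdot h)$ based at $1$. Write $x\approx y$ if $|x-y|$ is bounded in terms of the graph and $c$ only. Recall that $\langle g\rangle$ has finite index in $C_K(g)$ when $g$ has infinite order [BH, III.Γ.3.10].

In each subgroup under consideration, choose a generating pair with $[A,B]=c$ that minimizes $|A|+|B|$. Put $a=|A|$ and $b=|B|$. Exchanging $A$ and $B$ inverts $c$, so it suffices to count the subgroups with $a\le b$. We first bound $a$, and may assume $a\ge2|c|$.

The pairs $(A,BA^{\pm1})$ have commutator $c$, so $|BA^{\pm1}|\ge b$ by minimality. Since $AB=cBA$, we have $|AB|\approx|BA|$. The quadrilateral with vertices
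$$1,\qquad A,\qquad AB,\qquad ABA^{-1}=cB$$
has sides $a,b,a,|cB|$ and diagonals $|AB|,|BA^{-1}|$. The four-point inequality gives $|AB|+|BA^{-1}|\le2b+O(1)$. Hence $|AB|\approx|BA|\approx|BA^{-1}|\approx b$, and so
$$(B\cdot A^{-1})\approx(A^{-1}\cdot B^{-1})\approx(B^{-1}\cdot A)\approx(A\cdot cB)\approx a/2 .$$

For $g\in\{A^{\pm1},B^{\pm1},cB\}$, let $u_g$ be the point at distance $a/2$ along a geodesic from $1$ to $g$. By thinness of triangles, these five points lie within bounded distance of a single vertex $u\in K$.

The point $cu_B$ lies at distance $a/2$ along a geodesic from $c$ to $cB$, so it is boundedly close to $u_{cB}$. For $g=A,B$, the point $gu_{g^{-1}}$ lies at distance $a/2$ along a geodesic from $g$ to $1$. Therefore
$$|u^{-1}cu|\approx0,\qquad |u^{-1}Au|\approx0,\qquad |u^{-1}Bu|\approx b-a .$$

The first estimate confines $u$ to finitely many right cosets of $C_K(c)$, hence of $\langle c\rangle$. So $u=c^kw$ with $|w|\approx0$. The pair $(c^{-k}Ac^k,c^{-k}Bc^k)$ generates the same subgroup, has commutator $c$, and has total length $\approx b-a$. Minimality gives $a+b\le b-a+O(1)$, so $a$ is bounded.

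Thus there are finitely many possibilities for $A$, and $A\ne1$. Given $A$, the equation $BA^{-1}B^{-1}=A^{-1}c$ determines the coset $BC_K(A)$. This leaves finitely many possibilities for $B\langle A\rangle$, hence for $\langle A,B\rangle$. ∎

## 3. The manifolds

Let $\zeta=e^{2\pi i/5}$ and $\tau=(1+\sqrt5)/2$, so that $\tau^{-1}=\zeta+\zeta^{-1}$. We regard $\Lambda=\mathbb Z[\zeta]$ both as a subring of $\mathbb C$ and as a lattice in $V=\Lambda\otimes\mathbb R$. Identify $V$ with $\mathbb C^2$ by $\zeta^j\mapsto(\zeta^j,\zeta^{2j})$, and let $T=V/\Lambda$.

For $k\in\mathbb Z/5$, the subgroup $\zeta^k\mathbb Z[\tau]$ spans the plane
$$L_k=\zeta^k\mathbb R\times\zeta^{2k}\mathbb R\subset V .$$
Let $T_k\subset T$ be its image, and put $\mathcal L=\bigcup_k(L_k+\Lambda)$. For $j\ne k$ we have $\Lambda=\zeta^j\mathbb Z[\tau]\oplus\zeta^k\mathbb Z[\tau]$. So any two of the five 2-tori $T_k$ meet only at $0$.

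Orient $T_k$ by the basis $\zeta^k,\zeta^k\tau^{-1}$. In $H_2(T)=\bigwedge^2\Lambda$,
$$\sum_k[T_k]=\sum_k\zeta^k\wedge(\zeta^{k+1}+\zeta^{k-1})=0 .$$
Let $D$ be a small open round ball about $0$. Then $\Sigma=\bigcup_kT_k\setminus D$ consists of five disjoint one-holed tori, and its class in $H_2(T\setminus D,\partial D)\cong H_2(T)$ is zero. By duality, its Thom class is the coboundary of a class on its complement. So for each $m\ge2$ there is a homomorphism
$$\mu:H_1\Big(T\setminus\bigcup_kT_k\Big)\to\mathbb Z/m$$
sending every oriented meridian to $1$. Fix any such $\mu$.

**Definition.** $W=W_m$ is the $m$-fold cyclic cover of $T\setminus D$, branched along $\Sigma$, determined by $\mu$.

The same $\mu$ defines a branched cover $\pi:W^\circ\to T^\circ=T\setminus\{0\}$. It is a proper map, and it is one-to-one over the branch locus. The manifold $W^\circ$ is $W$ together with the collar
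$$E=\pi^{-1}(\overline D\setminus\{0\})\cong\partial W\times(0,1].$$
Put $\Gamma=\pi_1W=\pi_1W^\circ$, and let $P\le\Gamma$ be the image of $\pi_1E$. We have
$$\chi(W)=m\,\chi(T\setminus D)-(m-1)\chi(\Sigma)=4m-5 .$$

**Lemma 3.1.** *$\partial W$ is a connected closed hyperbolic 3-manifold.*

*Proof.* It is a cyclic cover of $S^3=\partial D$, totally ramified along the five great circles $S^3\cap L_k$. In particular it is connected.

The maps $(z,w)\mapsto(\zeta z,\zeta^2w)$ and $(z,w)\mapsto(\bar z,\bar w)$ generate a dihedral group of order 10. Its subgroup of order 5 acts freely on $S^3$, and its five involutions fix exactly these five circles. The quotient is $S^3$, and the image of the circles is the figure-eight knot. This is the classical description of $L(5,2)$ as the double branched cover of that knot; see [Wal] or [Mar, Introduction].

So $\partial W$ is a finite orbifold cover of the figure-eight knot orbifold with cone angle $2\pi/(2m)$. The figure-eight orbifold with cone angle $2\pi/n$ is hyperbolic for all $n\ge4$ [HKM]. ∎

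## 4. A hyperbolic cone-manifold of dimension five

### 4.1 Pentagrams

In this subsection, points of $\Lambda$ are viewed in the plane $\mathbb C$. Let $U=\{\pm\zeta^k\tau^e:k,e\in\mathbb Z\}$, a group of units of $\Lambda$. Let $G$ be the group of similarities
$$x\mapsto ux+\lambda,\qquad x\mapsto u\bar x+\lambda\qquad(u\in U,\ \lambda\in\Lambda).$$
It also acts affinely on $V$, preserving $\mathcal L$.

For $j\in\mathbb Z/5$ put
$$q_j=\frac{\zeta^j-1}{\zeta-1},\qquad a_j=q_{j-2}+q_{j+2},\qquad b_j=q_{j-1}+q_{j+1}.$$
The $a_j$ are the vertices of a regular pentagon, and the $b_j$ are the crossing points of its diagonals. Let $\Pi_0\subset\Lambda$ be this set of ten points. Call $a_j$ and $b_j$ *opposite*.

Since $q_{j+1}-q_j=\zeta^j$ and $q_{j+2}-q_j=-\tau\zeta^{j+3}$, the difference of two distinct non-opposite points lies in $U$. Its length is $\tau^e$, where the *exponent* $e$ is as follows.

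| difference of indices | $aa$ | $ab$ | $bb$ |
|---|---|---|---|
| $\pm1$ | 1 | 1 | $-1$ |
| $\pm2$ | 2 | 0 | 0 |

Opposite points are at distance $2\sin72^\circ\in(\tau,\tau^2)$, so their difference is not in $U$.

A *pentagram* is a $G$-translate of $\Pi_0$. A *face* is a nonempty subset of a pentagram containing no opposite pair. Equivalently, all its nonzero differences lie in $U$, a condition that does not depend on the pentagram.

Every similarity between faces with at least two points belongs to $G$, as one sees from its effect on two points. In particular, the stabilizer of $\Pi_0$ is dihedral of order 10, acting on indices by $j\mapsto\pm j+k$.

**Lemma 4.1.** *The number $v(F)$ of pentagrams containing a face $F$ is as follows. No face with five points is collinear.*

| number of points | 2 | 3 | 4 | 5 |
|---|---|---|---|---|
| $F$ collinear | 16 | 4 | 2 | – |
| $F$ not collinear | – | 6 | 3 | 2 |

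*Proof.* Let $n$ be the number of faces of $\Pi_0$ similar to $F$, and let $\sigma$ be the number of isometries of the plane preserving $F$. Exactly $n\sigma$ elements of $G$ carry $F$ into $\Pi_0$, so $v(F)=n\sigma/10$. We read off $n$ and $\sigma$ from the exponents.

*Two points.* Here $n=40$ and $\sigma=4$.

*Three points.* Each of the ten triples of indices carries eight faces. Two are collinear, with exponents $(e,e+1,e+2)$. Three have exponents $(e,e,e+1)$, and three have exponents $(e,e+1,e+1)$. So $n=20,30,30$ respectively, and $\sigma=2$ in each case.

*Four points.* Rotate so that the indices are $1,2,3,4$, and write the face as a word in $a,b$. Up to reversal there are ten words. A palindrome accounts for 5 faces of $\Pi_0$, and any other word accounts for 10.

The face $abba$ is collinear, with $n=5$ and $\sigma=4$. For each other word, one of the two complementary paths $1234$ and $3142$ has three equal edges. Rescale so that these have exponent 1; if both paths have equal edges, use the shorter. The exponents along the other path, up to reversal, then determine the similarity class.

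| exponents | words | $n$ | $\sigma$ |
|---|---|---|---|
| $(2,2,2)$ | $aaaa,\ bbbb,\ baab$ | 15 | 2 |
| $(2,0,0)$ | $aaab,\ abab,\ abbb$ | 30 | 1 |
| $(2,2,0)$ | $aaba,\ aabb,\ babb$ | 30 | 1 |

*Five points.* Use words indexed by $0,\dots,4$. The regular pentagons $aaaaa$ and $bbbbb$ give $n=2$ and $\sigma=10$. The other 30 faces form three similarity classes, each with $n=10$ and $\sigma=2$. They consist of the rotations of:

- $abbbb$ and $abaab$, related by the homothety of ratio $\tau$ centred at $a_0$;
- $bbaab$ and $baaaa$, related by the homothety of ratio $-\tau$ centred at $b_0$;
- $aabba$ and $babba$, related by reflection in the line $a_1a_4$. ∎

### 4.2 The complex of cross-polytopes

Let $C=\{x\in\mathbb R^5:\sum|x_i|\le1\}$. In the Klein model, $C$ minus its ten vertices is the regular ideal cross-polytope in $\mathbb H^5$.

Its vertex figure is the regular Euclidean 4-dimensional cross-polytope. That polytope tiles $\mathbb R^4$ in the honeycomb $\{3,3,4,3\}$, with 3, 6 and 24 tiles around each triangle, edge and vertex [Cox]. So the normal link in $C$ of a face with 4, 3 or 2 vertices has, respectively, $1/3$, $1/6$ or $1/24$ of the volume of the round sphere of the same dimension.

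For each pentagram $\Pi$, take a copy $C_\Pi$ of $C$ with vertex set $\Pi$, in which opposite points are antipodal. The proper faces of $C_\Pi$ are the simplices spanned by the faces of $\Pi$. Form a complex $Z$ by identifying, affinely, all simplices with the same vertex set. These identifications are hyperbolic isometries.

Let $Z^\circ=Z\setminus\Lambda$, with its piecewise hyperbolic metric. It is locally finite by Lemma 4.1. The group $G$ acts on it by isometries, transitively on the 5-cells. Let $Y\subset Z$ be the union of the simplices spanned by collinear faces; this includes all edges.

Write $\mathbb H^5(\theta)$ for hyperbolic space with cone angle $\theta$ around an *axis* $\mathbb H^3$. Its metric is
$$\cosh^2t\;g_{\mathbb H^3}+dt^2+\sinh^2t\;d\vartheta^2,\qquad t\ge0,\quad\vartheta\in\mathbb R/\theta\mathbb Z .$$

**Proposition 4.2.** *Away from $Y$, the space $Z^\circ$ is locally isometric to $\mathbb H^5$. Near $Y$ it is locally isometric to $\mathbb H^5(4\pi/3)$, with $Y$ corresponding to the axis.*

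*Proof.* Let $F$ be a face with at least two points. Its normal link $\operatorname{Lk}F$ is a piecewise spherical complex of dimension $d=5-|F|$, with $v(F)$ top cells. It suffices to prove the following, which we do by induction on $d$:

- if $F$ is not collinear, then $\operatorname{Lk}F$ is the round sphere $S^d$;
- if $F$ is collinear, then $\operatorname{Lk}F$ is the spherical join of $S^{d-2}$ with a circle of length $4\pi/3$, and $S^{d-2}$ is the set of directions in $Y$.

For $d=0$ the link is two points. For $d=1$ it is therefore a closed 1-manifold. It consists of three or two arcs of length $2\pi/3$, each with distinct endpoints, so it is a circle of the required length.

Let $d=2$ or $3$. By induction, $\operatorname{Lk}F$ is locally spherical, except for cone angle $4\pi/3$ along the directions in $Y$.

*The link is connected.* Let $\Pi$ be any pentagram containing $F$. It lies on two circles, so any line contains at most four of its points. Hence one of the $5-|F|$ opposite pairs $\{x,y\}$ of $\Pi$ disjoint from $F$ has both $F\cup\{x\}$ and $F\cup\{y\}$ non-collinear.

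Each of these two faces lies in 3 pentagrams if $d=2$, and in 6 if $d=3$. At most two pentagrams contain both $x$ and $y$, because a pentagram is determined by one outer vertex and its opposite point. So the component containing the cell of $\Pi$ has at least 4 top cells if $d=2$, and at least 10 if $d=3$. This is more than half of $v(F)$. As $\Pi$ was arbitrary, the link is connected.

*The non-collinear case.* Here $d=2$. The link is a closed connected spherical surface of area $4\pi$, so it is $S^2$.

*The collinear case.* Let $\rho\in G$ be the reflection in the line $\ell$ through $F$. No two elements of $U$ are perpendicular, so $\rho$ preserves no face that is not contained in $\ell$. It also preserves no pentagram, since it would preserve the outer pentagon, which is a face.

Thus the fixed set of $\rho$ on $\operatorname{Lk}F$ is exactly the singular set, and $\rho$ acts by a half-turn on its normal circles. The singular set is nonempty, since $F$ lies in a collinear face with four points. So $\operatorname{Lk}F/\rho$ is a closed connected spherical orbifold with cone angle $2\pi/3$ along a nonempty locus. The ratio of its volume to that of $S^d$ is
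$$\tfrac12\cdot\tfrac46=\tfrac12\cdot\tfrac{16}{24}=\tfrac13 .$$

A closed connected spherical orbifold of dimension $d\ge2$ is the quotient of $S^d$ by a finite group of isometries [Rat, §13.3]. Here that group has order 3, so it is generated by a rotation about some $S^{d-2}$. The double cover of this quotient branched along $S^{d-2}$ is the claimed join. ∎

### 4.3 Maps between $Z$ and $V$

Define a $G$-equivariant map $p:Z\to V$ as follows. Send each vertex to itself in $\Lambda\subset V$, and send the centre of $C_\Pi$ to the barycentre of $\Pi$ in $V$. Extend affinely over the cone from the centre to each facet.

**Lemma 4.3.** *We have $p^{-1}(\mathcal L)=Y$ and $p^{-1}(\Lambda)=\Lambda$.*

*Proof.* Define $f:V\to\mathbb R^2$ by $f(\sum_{j=0}^4x_j\zeta^j)=(x_1-x_4,\ x_2-x_3)$. Then $\ker f=L_0$ and $f^{-1}(\mathbb Z^2)=L_0+\Lambda$. On $\Pi_0$ it takes the values
$$a_3\mapsto(0,0),\qquad a_2,a_4,b_0,b_1\mapsto(1,0),\qquad b_3\mapsto(2,0),$$
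$$b_2,b_4\mapsto(1,1),\qquad a_0,a_1\mapsto(2,1).$$

Their convex hull is a quadrilateral. Its only integer points are its four corners and the boundary point $(1,0)$. The interior of $C_{\Pi_0}$ maps into the interior of this quadrilateral, so it misses $\mathbb Z^2$. No face contains both $a_3$ and $b_3$. Hence an interior point of the simplex spanned by a face $F$ maps into $\mathbb Z^2$ exactly when $f$ is constant on $F$.

By equivariance, $p(z)\in L_k+\Lambda$ exactly when $z$ lies in a simplex whose vertices lie in one translate of $L_k$. A face has this property for some $k$ exactly when it is collinear in $\mathbb C$. It has the property for two values of $k$ only when it is a single point. Both claims follow. ∎

Let $\mathcal T$ be the Coxeter triangulation of $V$ of type $\tilde A_4$, cut out by the hyperplanes $x_i-x_j\in\mathbb Z$. Its vertex set is $\Lambda$. Its 4-simplices are spanned by the closed five-step lattice paths whose steps are $\zeta^0,\dots,\zeta^4$ in some cyclic order.

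**Lemma 4.4.** *The vertex set of every simplex of $\mathcal T$ is a face. Hence there is a $\Lambda$-equivariant simplicial embedding $i:V\to Z$ with $p\circ i=\mathrm{id}$.*

*Proof.* Elements of $G$ realize the substitutions $j\mapsto\pm j+k$ and the reversal of the cyclic order. Up to these operations there are four cyclic orders, namely $01234$, $14203$, $34201$ and $32401$. They are traced respectively by
$$q_0q_1q_2q_3q_4,\qquad b_0b_3b_1b_4b_2,\qquad a_0b_3b_1b_4b_2,\qquad a_0b_3a_1b_4b_2 .$$
The first is $G$-equivalent to $\{a_0,\dots,a_4\}$. The others are faces of $\Pi_0$. ∎

## 5. Asphericity and centralizers

**Theorem 5.1.** *The manifold $W$ is aspherical, $\partial W$ is $\pi_1$-injective, $P$ is malnormal in $\Gamma$, and $\Gamma$ has cyclic centralizers.*

We exhibit $W^\circ$ as a retract of a complete locally CAT$(-1)$ space $N$.

### Step 1: the space $N$

The translation group $\Lambda$ acts freely and properly on $Z^\circ$. Let $N_0=Z^\circ/\Lambda$, and let $Y_0$ be the image of $Y\setminus\Lambda$. By Lemmas 4.3 and 4.4 we obtain maps $p:N_0\to T^\circ$ and $i:T^\circ\to N_0$. Put
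$$N=\{(z,w)\in N_0\times W^\circ:\ p(z)=\pi(w)\}.$$
Define $r:N\to W^\circ$ and $s:W^\circ\to N$ by
$$r(z,w)=w,\qquad s(w)=(i\pi(w),w).$$
Then $r\circ s=\mathrm{id}$.

The projection $N\to N_0$ is proper. By Lemma 4.3, it is a $\mathbb Z/m$-covering away from $Y_0$ and is one-to-one over $Y_0$.

We claim that the local monodromy group around each $y\in Y_0$ is all of $\mathbb Z/m$. By Proposition 4.2, this group is locally constant in $y$. It is everything when $y\in i(T^\circ)$, because $i$ carries small meridians of the branch locus to small loops with monodromy $1$.

Moreover, every component of $Y_0$ meets $i(T^\circ)$. Indeed, every component contains an edge. An edge of exponent $e$ lies in a collinear triangle with exponents $(e-1,e,e+1)$. Moving through such triangles, we reach an edge of exponent $0$, and these edges belong to $\mathcal T$. This proves the claim. It also shows that $N_0$ is connected, and hence so is $N$.

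So $N\to N_0$ is a standard $m$-fold branched cover along $Y_0$. With the pulled-back length metric, $N$ is locally isometric to $\mathbb H^5$ or to $\mathbb H^5(4\pi m/3)$. Since $4\pi m/3>2\pi$, it is locally CAT$(-1)$ [BH, II.3.14–15].

Choose a symmetric family of small disjoint horoballs at the vertices of $C$, each meeting only the faces that contain its vertex. Let $\beta$ be the depth into these horoballs, extended by zero. This defines 1-Lipschitz functions, all denoted $\beta$, on $Z^\circ$, on $N_0$, on $N$ and on the universal cover $\tilde N$.

The group $G$ acts cocompactly on each sublevel set of $\beta$ in the locally compact space $Z^\circ$. Hence $Z^\circ$ is complete, and so are $N_0$ and $N$. By the Cartan–Hadamard theorem [BH, II.4.1], $\tilde N$ is a proper CAT$(-1)$ space. Therefore $N$ is aspherical, and so is its retract $W^\circ\simeq W$.

### Step 2: the cusps of $N$

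Let $\Delta=\pi_1N$ and $H=\{\beta\ge1\}\subset N$. Call the components of the preimage of $H$ in $\tilde N$ *cusps*.

Moving at unit speed towards the ideal vertex preserves every open cell. So this motion lifts to a semiflow $\Phi_t$ on $H$ and on each cusp. The map $\Phi_t$ increases $\beta$ by $t$ and does not increase lengths.

**(a) Every component of $H$ is $\pi_1$-injective in $N$.** By [BH, II.4.14], it suffices to show that the closed set $H$ is locally convex.

Near a nonsingular point, $H$ is a horoball. Near a singular point, it is a horoball centred at an ideal point of the axis. A geodesic in $\mathbb H^5(\theta)$ lies either in a wedge of angle less than $\pi$, or in a union of two half-hyperplanes bounded by the axis. Such a union is intrinsically $\mathbb H^4$. In both cases, convexity follows from the convexity of ordinary horoballs.

**(b) No nontrivial element of $\Delta$ preserves two distinct cusps.** Flow lines are geodesic rays, because $\beta$ is 1-Lipschitz. Those in one cusp stay a bounded distance apart. Those in different cusps diverge, because a path between them must pass through $\{\beta<1\}$. So each cusp has a centre in $\partial\tilde N$, and distinct cusps have distinct centres.

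An element preserving two cusps preserves the geodesic line joining their centres. The two ends of this line eventually lie in the two cusps. The part of the line outside both is therefore nonempty, bounded and invariant. So the element has a fixed point, and is trivial.

**(c) If $g\in\Delta$ preserves no cusp, then its centralizer is infinite cyclic.** When $\beta(x)\ge2$ we have $d(x,gx)\ge2$.

Each point of $Z^\circ$ has a model ball neighbourhood disjoint from its nontrivial $\Lambda$-translates. The group $G$ normalizes $\Lambda$ and acts cocompactly on $\{\beta\le2\}$. So there is $\varepsilon\in(0,2)$ such that every $\varepsilon$-ball centred in $\{\beta\le2\}$ lies in such a model ball. These model balls embed in $N_0$, and the components of their preimages in $N$ are contractible. It follows that $d(x,gx)\ge\varepsilon$ for all $x\in\tilde N$.

If $y$ is the midpoint of $[x,gx]$, then $d(x,g^2x)\ge2d(y,gy)\ge 2\varepsilon$. Iterating gives $d(x,g^{2^k}x)\ge2^k\varepsilon$. So $g$ is loxodromic and has a unique axis. Its centralizer acts freely and properly by isometries on that line, and is therefore infinite cyclic.

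### Step 3: returning to $W$

Let $E'\subset E$ be the preimage of a punctured ball so small that $s(E')\subset H$, and take the base point in $E'$. The semiflow preserves $s(E')$, since geodesics are straight in the Klein model.

A compact set $J\subset H$ meets only finitely many cells, and $p$ sends vertices into $\Lambda$. Hence
$$r\Phi_t(J)\subset E\quad\text{for all large }t.\tag{$*$}$$

Suppose that a loop $\gamma$ in $E'$ is null-homotopic in $W^\circ$. By (a), $s\gamma$ bounds a disc in $H$. Flow this disc for a long time and apply $r$. By $(*)$, $\gamma$ is null-homotopic in $E$. So $\partial W$ is $\pi_1$-injective. By Lemma 3.1, $P$ is a closed hyperbolic 3-manifold group, so it has cyclic centralizers.

Let $Q\le\Delta$ be the fundamental group of the component of $H$ containing $s(E')$. It is the stabilizer of a cusp, so it is malnormal by (b). We have $s_*P\le Q$, and $(*)$ gives $r_*Q\le P$. Thus $P=s_*^{-1}(Q)$. Since $s_*$ is injective, $P$ is malnormal in $\Gamma$.

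Finally, let $1\ne g\in\Gamma$. If $s_*g$ preserves no cusp, then $C_\Gamma(g)$ is infinite cyclic by (c). Otherwise $s_*g$ is freely homotopic into $H$, and $(*)$ shows that $g$ is conjugate into $P$. By malnormality its centralizer lies in that conjugate of $P$, so it is again infinite cyclic. This proves Theorem 5.1. ∎

## 6. Infinitely many one-holed tori with one boundary

Let $h:\Gamma\to\pi_1T=\Lambda$ be the homomorphism induced by $\pi$.

**Lemma 6.1.** *There are $A,B\in\Gamma$ with $h(A)=1$ and $h(B)=\zeta$ such that $[A,B]$ is a nontrivial element of $P$.*

*Proof.* The triangles $\{0,1,1+\zeta\}$ and $\{0,\zeta,1+\zeta\}$ belong to $\mathcal T$. Together they project to a 2-torus $S\subset T$ with fundamental group $\mathbb Z+\mathbb Z\zeta$. By Lemmas 4.3 and 4.4, their edges lie in $\mathcal L$ and their interiors miss $\mathcal L$.

Lift each open triangle to $W^\circ$ in any way. Since $\pi$ is proper and one-to-one over the branch locus, the two lifts extend to a continuous lift $S\setminus\{0\}\to W^\circ$.

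Choose a free basis of $\pi_1(S\setminus\{0\})$ that maps to $1,\zeta$ and whose commutator is a small loop around $0$. That loop lifts into $E$. So the images $A,B$ of the basis satisfy $[A,B]\in P$.

The group $\langle A,B\rangle$ surjects onto $\mathbb Z^2$, so it is not cyclic. By Theorem 5.1 it is therefore not abelian. ∎

**Lemma 6.2.** *There are an integer $e\ge1$ and an automorphism $\phi$ of $\Gamma$ that fixes $P$ pointwise and satisfies $h\circ\phi=\tau^{2e}h$.*

*Proof.* Multiplication by the unit $\tau^2$ acts on $V$ by $(z,w)\mapsto(\tau^2z,\tau^{-2}w)$. It induces a diffeomorphism $\psi$ of $T$ that fixes $0$ and preserves each $T_k$. Some power $\psi^e$ fixes $\mu$ in the finite group $H^1(T\setminus\bigcup T_k;\mathbb Z/m)$. So $\psi^e$ lifts to a homeomorphism of $W^\circ$.

The linear maps
$$(z,w)\mapsto(\tau^{2t}z,\tau^{-2t}w),\qquad0\le t\le e,$$
preserve each plane $L_k$. On a sufficiently small punctured ball they give an isotopy, inside $D$, from the inclusion to $\psi^e$. This isotopy preserves the branch locus and its complement.

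Let $E''$ be the preimage of this punctured ball. Lift the isotopy, starting from the inclusion $E''\to W^\circ$. The complement of the branch locus in $E''$ is connected, so the final map is the restriction of one of the $m$ lifts of $\psi^e$. Call that lift $\tilde\psi$.

Let $\phi=\tilde\psi_*$, where base points are identified along the track of the isotopy. Then $\phi$ fixes $P$ pointwise. Since $\tilde\psi$ covers $\psi^e$, we have $h\phi=\tau^{2e}h$. ∎

**Theorem 6.3.** *The group $\Gamma$ does not embed in a hyperbolic group.*

*Proof.* Let $c=[A,B]\ne1$. Since $c\in P$,
$$[\phi^n(A),\phi^n(B)]=c\qquad\text{for all }n\in\mathbb Z .$$
The subgroup $\langle\phi^n(A),\phi^n(B)\rangle$ has image $\tau^{2en}(\mathbb Z+\mathbb Z\zeta)$ under $h$. These images are lattices in $\mathbb C$ with different covolumes, so the subgroups are pairwise distinct. As $\Gamma$ is torsion-free, Proposition 2.1 rules out an embedding in a hyperbolic group. ∎

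## 7. Proofs of the main theorems

**Lemma 7.1.** *Suppose that a group acts on a tree without inversions, that the vertex stabilizers have cyclic centralizers, and that no nontrivial element fixes two distinct edges. Then the group has cyclic centralizers.*

*Proof.* If $g\ne1$ is elliptic, its fixed set is a vertex or a single edge. Its centralizer preserves that set, so it lies in a vertex stabilizer containing $g$. If $g$ is hyperbolic, its centralizer acts faithfully by translations on its axis. In both cases the centralizer is infinite cyclic. ∎

**Proof of Theorem A.** By Theorem 5.1, $W_m$ is aspherical and $\Gamma$ has cyclic centralizers. A compact connected smooth 4-manifold with nonempty boundary collapses onto a finite complex of dimension at most 3. Since $\Gamma$ contains the closed aspherical 3-manifold group $P$, its cohomological dimension is exactly 3.

The boundary of $W_m$ is aspherical and $\pi_1$-injective. So the double $X_m$ is aspherical, with
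$$\pi_1X_m=\Gamma*_P\Gamma,\qquad\chi(X_m)=2\chi(W_m)=8m-10 .$$
Because $P$ is malnormal, Lemma 7.1 applies to the Bass–Serre tree. Both groups contain $\Gamma$, so Theorem 6.3 gives part (3). ∎

**Proof of Theorem B.** We use induction on $n$, starting from $X_2$. Let $M$ be an example of dimension $n$.

Relative strict hyperbolization, applied to $M\times[0,1]$, gives a compact smooth aspherical $(n+1)$-manifold $R$ with two $\pi_1$-injective boundary components homeomorphic to $M$. Moreover, $\pi_1R$ is hyperbolic relative to the two boundary subgroups [Bel, §1 and Theorem 1.1].

In a torsion-free relatively hyperbolic group, the peripheral subgroups form a malnormal family, and every element not conjugate into one of them has infinite cyclic centralizer [Os1, Os2]. Hence $\pi_1R$ has cyclic centralizers.

The double of $R$ is a closed smooth aspherical $(n+1)$-manifold, and its fundamental group has cyclic centralizers by Lemma 7.1. That group contains $\pi_1M$, so it embeds in no hyperbolic group. ∎

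## References

- [AOS] G. Avramidi, B. Okun, K. Schreve, *Homology growth, hyperbolization, and fibering*, Geom. Funct. Anal. 34 (2024).
- [Bel] I. Belegradek, *Aspherical manifolds with relatively hyperbolic fundamental groups*, Geom. Dedicata 129 (2007); arXiv:math/0509490.
- [Bes] M. Bestvina, *Questions in geometric group theory*, problem list, updated 2004.
- [Bra] N. Brady, *Branched coverings of cubical complexes and subgroups of hyperbolic groups*, J. London Math. Soc. 60 (1999).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Cox] H. S. M. Coxeter, *Regular Polytopes*, 3rd ed., Dover, 1973.
- [Cr] T. Cremaschi, *A locally hyperbolic 3-manifold that is not hyperbolic*, arXiv:1711.11568.
- [Del] T. Delzant, *L'image d'un groupe dans un groupe hyperbolique*, Comment. Math. Helv. 70 (1995).
- [GKL] G. Gardam, D. Kielak, A. Logan, *Algebraically hyperbolic groups*, arXiv:2112.01331.
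- [GT] M. Gromov, W. Thurston, *Pinching constants for hyperbolic manifolds*, Invent. Math. 89 (1987).
- [HKM] H. Helling, A. C. Kim, J. Mennicke, *A geometric study of Fibonacci groups*, J. Lie Theory 8 (1998).
- [IMM] G. Italiano, B. Martelli, M. Migliorini, *Hyperbolic 5-manifolds that fiber over $S^1$*, Invent. Math. 231 (2023); arXiv:2105.14795.
- [KL] A. Kent, C. Leininger, *Atoroidal surface bundles*, arXiv:2405.12067.
- [Mar] B. Martelli, *A 4-dimensional pseudo-Anosov homeomorphism*, arXiv:2511.10530.
- [OAI] OpenAI, *Baumslag–Solitar-free one-relator groups are hyperbolic*, preprint, September 2026, github.com/openai/math.
- [Os1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).
- [Os2] D. Osin, *Elementary subgroups of relatively hyperbolic groups and bounded generation*, Internat. J. Algebra Comput. 16 (2006).
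- [Rat] J. Ratcliffe, *Foundations of Hyperbolic Manifolds*, 2nd ed., Springer, 2006.
- [Wal] G. Walsh, *Great circle links and virtually fibered knots*, Topology 44 (2005).
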